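\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\renewcommand{\thesection}{\Roman{section}}
\newcommand{\R}{\mathbb R}
\newcommand{\V}{\mathcal V}
\newcommand{\K}{\mathcal K}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\bull}{\quad$\blacksquare$\medskip}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}\ }
\newcommand{\pf}{\smallskip\noindent{\em Proof:\/}\ }

\begin{document}

\title{The Exact Order of Locality of Schr\"odinger Spectral Functions and of Their Green Kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Estrada and Fulling showed that the spectral density of an elliptic operator is determined at high energy by local data, up to an error that decays rapidly in the Ces\`aro sense. Parnovski and Shterenberg conjectured that for $-\Delta+V$ on $\R^d$, with $V$ and all its derivatives bounded, the spectral function is local to all orders without any averaging. We find the exact amount of averaging required when $d\ge2$.
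(1)~If two such potentials agree near a point, their normalized Riesz means of order $\alpha\ge0$ differ there by $O(\lambda^{(d-3(1+\alpha))/2})$, and $O$ cannot be replaced by $o$. In particular the conjecture is false in every dimension $d\ge2$.
(2)~If also $\nabla V=O(|x|^{-\sigma})$, the number $3$ is replaced by $(3-\sigma)/(1-\sigma)$, again optimally. Thus the conjecture holds for $\sigma=1$ and fails for each $\sigma<1$.
(3)~We obtain the corresponding sharp growth condition on the derivatives of $g$ under which the kernel of $g(tH)$ is local, pointwise in $t$, as $t\downarrow0$.
\end{abstract}

\section{Introduction}

This article concerns the extent to which the spectral function of
\[
H=-\Delta+V\quad\hbox{in }L^2(\R^d)
\]
is governed at high energy by the local values of $V$. The potential is real, smooth, and bounded together with all its derivatives. We write $E(x,y;\lambda)$ for the kernel of the spectral projector on $(-\infty,\lambda]$, and $e=\partial_\lambda E$ for the spectral density.

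The locality theorem of Estrada and Fulling \cite[Theorem 7.2]{EF} says, in this setting, that if $V_1=V_2$ on an open set $U$, then
\[
e_1(x,y;\lambda)-e_2(x,y;\lambda)=o(\lambda^{-\infty})\quad(C)\qquad\hbox{on }U\times U.\tag{1.1}
\]
The symbol $(C)$ allows an unspecified number of integrations in $\lambda$. Three questions arise.

\medskip
(i) {\em How much decay does a given number of integrations produce?}
For real $\alpha\ge0$ consider the Riesz integral
\[
I^\alpha(x,y;\lambda)=\int_{(-\infty,\lambda]}(\lambda-\lambda')^\alpha\,dE(x,y;\lambda').
\]
For integer $\alpha$ it is $\alpha!$ times the primitive of $e$ of order $\alpha+1$, and $\lambda^{-\alpha}I^\alpha$ is the normalized Riesz mean. Let $\V_\sigma$ consist of the potentials above that satisfy $\nabla V=O(|x|^{-\sigma})$, so that $\V_0$ is the whole class. For $0\le\sigma<1$ put
\[
p=\frac{1+\sigma}{1-\sigma}\,.\tag{1.2}
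\]
Theorem 3.1 states that, for potentials in $\V_\sigma$ and convex $U$,
\[
I_1^\alpha-I_2^\alpha=O\bigl(\lambda^{(d-2-p(1+\alpha))/2}\bigr)\qquad\hbox{on }U\times U.\tag{1.3}
\]
Our main result, Theorem 6.1, is that (1.3) is optimal for every $d\ge2$, every $\sigma<1$ and every $\alpha\ge0$.

\medskip
(ii) {\em Is one integration enough for all orders?}
Parnovski and Shterenberg \cite[Conjectures 1 and 2]{PS} conjectured that it is. In their formulation, $E_1-E_2=O(\lambda^{-\infty})$ on the diagonal of $U\times U$, or equivalently every $V\in\V_0$ satisfies
\[
E(x,x;\lambda)\sim\sum_{j=0}^\infty a_j(x)\lambda^{d/2-j}.\tag{1.4}
\]
This is known for compactly supported potentials \cite{PoSh,Va}, and for periodic and many almost periodic ones \cite{PS,Iv}. Galkowski, Parnovski and Shterenberg \cite{GPS} proved it for all of $\V_0$ when $d=1$. We show that it is false for every $d\ge2$. In general only the terms $j=0,1$ are valid (Corollary 6.1).

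\medskip
(iii) {\em For which $g$ is the kernel of $g(tH)$ local, pointwise in $t$, as $t\downarrow0$?}
Let $\K^\kappa$ be the class of smooth $g$ on $\R$ for which, with some $\gamma$ and all $n$,
\[
g^{(n)}(s)=O(s^{\gamma+\kappa n})\quad\hbox{as }s\to+\infty .
\]
The sufficient condition in \cite[Sec.~VI]{EF} is $\kappa=-1$. Theorem 7.1 shows that in $\V_\sigma$ the exact condition is $\kappa<p/2$.

\medskip
The answers for $d\ge2$ are collected below. Every entry in the first two rows is optimal.
\[
\begin{array}{c|c|c|c}
 &E_1-E_2&I_1^\alpha-I_2^\alpha&\hbox{Green kernels}\\ \hline
\sigma=0&\lambda^{(d-3)/2}&\lambda^{(d-3-\alpha)/2}&\kappa<1/2\\
0<\sigma<1&\lambda^{(d-2-p)/2}&\lambda^{(d-2-p(1+\alpha))/2}&\kappa<p/2\\
\sigma=1&\lambda^{-\infty}&\lambda^{-\infty}&\hbox{every }\kappa
\end{array}
\]
These results are specific to Schr\"odinger operators on $\R^d$, whereas (1.1) is stated in \cite{EF} for general operators on manifolds. In that generality H\"ormander's remainder $O(\lambda^{(d-1)/2})$ \cite{Ho} cannot be improved, as the sphere shows.

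The exponent $p$ has a mechanical meaning. The force $-\nabla V$ needs a time of order $\rho^p$ to turn around a particle of momentum $\rho=\sqrt\lambda$. The upper bound expresses this fact. For the lower bound we bend a fixed fraction of a spherical wave back to its source in just that time. The wave passes through many gratings, each of which changes its momentum slightly, and the gratings are designed to scatter nothing away at leading order.

The closest earlier estimate is Ivrii's \cite[Theorem 2.4]{Iv}. With $\varepsilon=h^2$ it gives the diagonal case $\alpha=\sigma=0$ of (1.3). He also obtains complete expansions for decaying perturbations, which overlaps with the last row of the table. Section III follows his strategy of combining long-time propagation with a Tauberian argument, but uses exponential weights in the manner of Combes and Thomas \cite{CT}. The lower bound is, as far as we know, new in every case. It uses Madelung's form of the Schr\"odinger equation \cite{Ma} and a two-scale WKB ansatz \cite{BLP}. Time-dependent potentials have been used before to drive solutions toward high Fourier modes, in work on the growth of Sobolev norms \cite{Bo,Ch}. Becker and Yang \cite{BY} recently used widely separated annular blocks, of a different design, to disprove Simon's $L^2$ conjecture.

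Section II fixes notation and lists the results we quote. Section III proves (1.3). In Section IV we solve the one-dimensional problem that describes a single grating, and in Section V we assemble gratings into a closed beam. Section VI contains the counterexample. The last section treats Green kernels.

\section{Preliminaries}

Throughout, $d\ge2$, $0\le\sigma<1$, $D=-i\partial$, $H_0=-\Delta$, and
\[
T=\rho^p,\qquad \rho\ge1 .
\]
A quantity is {\em negligible} if it is $O(\rho^{-N})$ for every $N$. A subset of $\V_\sigma$ is {\em bounded} if $\sup\langle x\rangle^\sigma|\nabla V|$ and the sup norms of $V$ and of each of its derivatives are bounded on it.

The measure $\mu_x=dE(x,x;\cdot)$ is positive and of polynomial growth. We have $|dE(x,y;\cdot)|\le\frac12(\mu_x+\mu_y)$, and $\|G(H)\delta_x\|^2=\int|G|^2d\mu_x$ for bounded Borel $G$ of compact support. We quote three standard results.

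\medskip
(A) {\em Functional calculus} \cite[Chap.~8]{DS}. For $\chi\in C_c^\infty(\frac14,4)$ and any $N$,
\[
\bigl(\chi(H/\rho^2)\delta_y\bigr)(z)=\Bigl(\frac\rho{2\pi}\Bigr)^d\int e^{i\rho(z-y)\cdot\xi}a(\xi)\,d\xi+O_{L^2}(\rho^{-N}).\tag{2.1}
\]
Here $a=a_{y,\rho}$ is supported where $|\xi|^2\in\supp\chi$, and $a=\chi(|\xi|^2)+O(\rho^{-1})$ with all derivatives. The estimates are uniform in $y$ and on bounded sets of potentials. The integral term is $O(\rho^d\langle\rho(z-y)\rangle^{-M})$ for all $M$, and its $L^2$ norm is $O(\rho^{d/2})$.

\medskip
(B) {\em Hadamard's construction} \cite[Sec.~17.4]{Ho3}. Let $H+c_0\ge0$. The kernel of $\cos(r\sqrt{H+c_0})$ is supported in $|x-y|\le|r|$. For every $N$ it differs by a $C^N$ function of $(r,x,y)$ from a finite sum $\sum_j h_j(x,y)\mathcal E_j(r,x-y)$. The distributions $\mathcal E_j$ do not depend on $V$, and the smooth coefficient $h_j(x,y)$ depends only on $V$ near the segment $[x,y]$.

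\medskip
(C) {\em Compactly supported potentials} \cite{PoSh,Va}. For $V\in C_c^\infty$ the expansion (1.4) holds. Its coefficients depend only on the derivatives of $V$ at $x$. In particular $a_0=(2\pi)^{-d}\operatorname{vol}\{|\xi|<1\}$ and $a_1=-\frac d2a_0V$. This is used only in Corollary 6.1.

\section{The Ces\`aro behavior of spectral densities}

In this section $B$ is a ball of radius $r_B$ centered at the origin, and $\ell=12(r_B+1)$. For real $\chi\in C_c^\infty(\frac14,4)$ let $k_t(x,y)$ be the kernel of $\chi(H/\rho^2)e^{-itH}$. We first show that a wave cannot return before a time of order $T$.

\head{Lemma 3.1.}{\em There is $c>0$ such that $k_t(x,y)$ is negligible for $x,y\in B$ and $\ell/\rho\le|t|\le cT$. The constant $c$ and the estimates are uniform on bounded subsets of $\V_\sigma$.}

\pf By complex conjugation we may take $t>0$. Choose $\tilde\chi\in C_c^\infty(\frac14,4)$ equal to $1$ on $\supp\chi$. Then
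\[
k_t(x,y)=\langle e^{-itH}f,g\rangle,\qquad f=\chi(H/\rho^2)\delta_y,\quad g=\tilde\chi(H/\rho^2)\delta_x .
\]
By (A), $g$ is negligible in $L^2$ outside the ball $|z|\le r_B+1$. By a partition of unity in $\xi$, we may replace $f$ by the integral in (2.1) with $\theta\cdot\xi\ge\frac13$ on $\supp a$, where $\theta$ is a unit vector. It then suffices to show that $e^{-itH}f$ is negligible in $L^2(\theta\cdot z\le t\rho/4)$.

The free wave $e^{-itH_0}f$ has phase $\rho[(z-y)\cdot\xi-t\rho|\xi|^2]$. If $\theta\cdot z\le t\rho/2$, then $|z-y-2t\rho\xi|$ is at least $t\rho/12$, and hence at least a constant times $t\rho+|z|$. Integration by parts shows that
\[
e^{-itH_0}f\ \hbox{ is negligible in }L^2(\theta\cdot z\le t\rho/2).\tag{3.1}
\]

Next we flatten the potential in the region that the wave has left. Take $\zeta\in C_c^\infty(|z|<\frac14)$ equal to $1$ for $|z|\le\frac18$. Put $V_s=V$ for $0\le s\rho<\ell$, and
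\[
V_s(z)=V(z)-\zeta\Bigl(\frac z{s\rho}\Bigr)\bigl(V(z)-V(0)\bigr)\qquad\hbox{for }s\rho\ge\ell .
\]
Since $|V(z)-V(0)|\le C|z|^{1-\sigma}$, we have $\|\nabla V_s\|_\infty\le C(s\rho)^{-\sigma}$ for $s\rho\ge\ell$. By (1.2), for $t\le cT$,
\[
\int_0^t\|\nabla V_s\|_\infty\,ds\le C\bigl(\ell/\rho+c^{1-\sigma}\rho\bigr).\tag{3.2}
\]
Let $\widetilde V_s$ be the convolution of $V_s$ with $\rho^{d/2}\varphi(\sqrt\rho\,\cdot)$, where $\varphi$ is real and $\hat\varphi\in C_c^\infty$ equals $1$ near $0$. The $V_s$ have uniformly bounded derivatives, so $\|\widetilde V_s-V_s\|_\infty$ is negligible. Moreover $\widetilde V_s$ is entire, and
\[
|\im\widetilde V_s(z)|\le C\rho^{-1/2}\|\nabla V_s\|_\infty\qquad\hbox{if }|\im z|\le2\rho^{-1/2}.\tag{3.3}
\]

Let $\mathcal U(s)$ be the propagator of $H_0+\widetilde V_s$ from time $0$. For fixed $t$ and $\eta\in\R^d$ put
\[
Y_\eta(s)=e^{-i\eta\cdot z}\,e^{-i(t-s)H_0}\,\mathcal U(s)\,e^{itH_0}\,e^{i\eta\cdot z}.
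\]
Then $Y_\eta(0)=I$ and
\[
i\partial_sY_\eta=e^{-i(t-s)H_0}\,\widetilde V_s\bigl(\cdot-2(t-s)\eta\bigr)\,e^{i(t-s)H_0}\,Y_\eta .
\]
The Dyson series for this equation extends $Y_\eta$ to an entire function of $\eta$. Take $\eta=-i\theta/(t\sqrt\rho)$. By (3.2), (3.3) and Gronwall's inequality, $\|Y_\eta(t)\|\le e^{\sqrt\rho/8}$ if $c$ is small and $\rho$ is large. For compactly supported $f_1,g_1\in L^2$, analytic continuation from real $\eta$ gives
\[
\langle Y_0(t)f_1,g_1\rangle=\langle Y_\eta(t)e^{-i\eta\cdot z}f_1,\,e^{-i\bar\eta\cdot z}g_1\rangle .
\]
If $f_1$ is supported in $\theta\cdot z\ge t\rho/2$ and $g_1$ in $\theta\cdot z\le t\rho/4$, the right side is at most $e^{-\sqrt\rho/8}\|f_1\|\|g_1\|$ in modulus. Since $\mathcal U(t)=Y_0(t)e^{-itH_0}$, it follows from (3.1) that $\mathcal U(t)f$ is negligible in $L^2(\theta\cdot z\le t\rho/4)$, for $\ell/\rho\le t\le cT$.

Finally, $V-V_s$ is supported in $|z|\le s\rho/4$ and vanishes for $s\rho<\ell$. Hence $(V-\widetilde V_s)\mathcal U(s)f$ is negligible in $L^2$ for $0\le s\le cT$. By Duhamel's formula, so is $e^{-itH}f-\mathcal U(t)f$.\bull

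This controls the spectrum on intervals of length $1/T$.

\head{Lemma 3.2.}{\em If $J\subset[\rho^2/3,3\rho^2]$ is an interval of length at most $1/T$, then
\[
\mu_x(J)\le C\rho^{d-2}/T\quad(x\in B),\qquad\|1_B1_J(H)\|^2\le C/(\rho T).
\]
The constant depends only on $B$ and on a bounded subset of $\V_\sigma$ containing $V$.}

\pf Take $\chi\ge0$ equal to $1$ on $[\frac13,3]$. Take a Schwartz function $\phi\ge0$ with $\phi\ge1$ on $[-1,1]$ and $\supp\hat\phi\subset[-c,c]$. For $\lambda\in J$ we have $1_J\le\phi(T(\cdot-\lambda))\chi(\cdot/\rho^2)$. Fourier inversion gives
\[
\mu_x(J)\le\frac CT\int_{-cT}^{cT}|k_t(x,x)|\,dt,\qquad
\|1_B1_J(H)1_B\|\le\frac CT\int_{-cT}^{cT}\|1_B\chi(H/\rho^2)e^{-itH}1_B\|\,dt .
\]
By Lemma 3.1 only $|t|\le\ell/\rho$ matters, and the second estimate follows. For the first, use $\|e^{-itH}-e^{-itH_0}\|\le|t|\|V\|_\infty$ and (2.1) to get
\[
|k_t(x,x)|\le C\rho^d\bigl(|t|+\langle t\rho^2\rangle^{-2}\bigr).
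\]
The integral of this over $|t|\le\ell/\rho$ is $O(\rho^{d-2})$.\bull

Now let $V_1,V_2\in\V_\sigma$ agree on a convex open set $U$. Let $(x,y)$ range over a compact subset of $U\times U$, contained in $B\times B$, and put
\[
\nu=dE_1(x,y;\cdot)-dE_2(x,y;\cdot).
\]

\head{Lemma 3.3.}{\em The following integrals are negligible, uniformly in $(x,y)$ and $t$:}

(a) $\int\chi(\lambda/\rho^2)\,d\nu(\lambda)$, {\em for $\chi\in C_c^\infty(\R)$;}

(b) $\int\chi(\lambda/\rho^2)e^{-it\lambda}\,d\nu(\lambda)$, {\em for $\chi\in C_c^\infty(\frac14,4)$ and $|t|\le cT$.}

\pf Choose $c_0\ge0$ with $H_j+c_0\ge0$, and consider the tempered distribution
\[
w(r)=\int\cos\bigl(r\sqrt{\lambda+c_0}\bigr)\,d\nu(\lambda).
\]
By (B) and convexity, $w$ is smooth. By finite propagation speed it vanishes in a fixed neighborhood of $r=0$. For even $F\in C_c^\infty$ we have $\int F(\sqrt{\lambda+c_0})\,d\nu=(2\pi)^{-1}\langle w,\hat F\rangle$.

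For (a), take $F(s)=\chi((s^2-c_0)/\rho^2)$. Outside any neighborhood of $0$, the Schwartz seminorms of $\hat F$ are negligible.

For (b), Lemma 3.1 allows us to assume $|t|\le\ell/\rho$. Take
\[
F(s)=\chi((s^2-c_0)/\rho^2)e^{-it(s^2-c_0)},
\]
which is supported in $\rho/2\le|s|\le3\rho$ for large $\rho$. By nonstationary phase, the Schwartz seminorms of $\hat F$ on $|r|\ge7\ell$ are negligible. Let $\zeta\in C_c^\infty$ equal $1$ on $[-7\ell,7\ell]$. The remaining term is $\langle\zeta w,\hat F\rangle=\int\widehat{\zeta w}\,F\,ds$, which is negligible because $\widehat{\zeta w}$ decreases rapidly.\bull

\head{Theorem 3.1.}{\em Let $V_1,V_2\in\V_\sigma$ agree on a convex open set $U$, and let $\alpha\ge0$. Then
\[
I_1^\alpha(x,y;\lambda)-I_2^\alpha(x,y;\lambda)=O\bigl(\lambda^{(d-2-p(1+\alpha))/2}\bigr)\quad\hbox{as }\lambda\to\infty,
\]
uniformly on compact subsets of $U\times U$.}

\pf Put $\lambda=\rho^2$. Choose $\chi_1\in C_c^\infty(\frac12,2)$ equal to $1$ near $1$, and let
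\[
F(\lambda')=(\lambda-\lambda')_+^\alpha\,\chi_1(\lambda'/\lambda).
\]
By Lemma 3.3(a), $I_1^\alpha-I_2^\alpha$ differs negligibly from $\int F\,d\nu$.

Let $\hat\vartheta\in C_c^\infty(-c,c)$ equal $1$ near $0$, and put $\vartheta_T=T\vartheta(T\cdot)$. We have $|F^{(n)}(\lambda')|\le C_n|\lambda-\lambda'|^{\alpha-n}$ for $\lambda'\ne\lambda$, and therefore
\[
|F-F*\vartheta_T|(\lambda')\le CT^{-\alpha}\langle T(\lambda-\lambda')\rangle^{-2}.\tag{3.4}
\]
Indeed, for $T|\lambda-\lambda'|\le1$ this follows from the case $n=0$. Otherwise, expand $F$ to order $n\ge\alpha+2$ within distance $|\lambda-\lambda'|/2$ of $\lambda'$, and use the rapid decay of $\vartheta$ and the vanishing of its moments of positive order.

Take $\chi\in C_c^\infty(\frac13,3)$ equal to $1$ on $[\frac12,2]$, so that $F=\chi(\cdot/\lambda)F$. By Fourier inversion and Lemma 3.3(b), the integral of $\chi(\cdot/\lambda)(F*\vartheta_T)$ against $\nu$ is negligible. By (3.4) and Lemma 3.2, the integral of $\chi(\cdot/\lambda)(F-F*\vartheta_T)$ is $O(\rho^{d-2}T^{-1-\alpha})$.\bull

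\section{A one-dimensional model}

A grating acts on the transverse profile of a fast wave as a time-dependent potential on a circle. We need one that carries a Fourier mode exactly into the next. In this section $y\in\R/2\pi\mathbb Z$.

\head{Lemma 4.1.}{\em For every $\epsilon>0$ there are smooth functions $\psi(s,y)$ and $w(s,y)$, with $w$ real, such that
\[
(D_s+D_y^2+w)\psi=0,\qquad\psi=1\ \ (s\le-\epsilon),\qquad\psi=e^{iy}\ \ (s\ge\epsilon).
\]
Moreover $\psi$ has no zeros for $s\ne0$. Near $s=0$ we have $w=0$, and $\psi$ is a trigonometric polynomial of degree one in $y$.}

\pf Start from the free solution
\[
\psi^0=\sqrt{\tfrac25}\,\Bigl[e^{-is}\bigl(e^{iy}+\tfrac i2e^{-iy}\bigr)-1-\tfrac i2\Bigr],\qquad\oint|\psi^0|^2dy=2\pi .
\]
With $z=e^{iy}$, it is a nonzero multiple of $z^{-1}[z^2-(1+\frac i2)e^{is}z+\frac i2]$. At $s=0$ the roots are $i/2$ and $1$, and the latter moves with velocity $(-4+3i)/5$, into the unit disc. Decrease $\epsilon$ if necessary. Then $\psi^0(s,\cdot)$ has no zeros for $0<|s|\le\epsilon$, and its winding number is $0$ for $s<0$ and $1$ for $s>0$.

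If $\psi=\sqrt Ne^{i\theta}$ with $N>0$, the function $w=-(D_s+D_y^2)\psi/\psi$ is real precisely when
\[
\partial_sN+2\partial_y(N\partial_y\theta)=0.\tag{4.1}
\]
Take $\chi\in C_c^\infty(-\epsilon,\epsilon)$ with $0\le\chi\le1$ and $\chi=1$ near $0$. Put $N=\chi(s)|\psi^0|^2+1-\chi(s)$. For $s\ne0$ this is positive, and $\oint N\,dy=2\pi$. So (4.1) has the periodic solutions
\[
\partial_y\theta=\frac1N\Bigl(c(s)-\frac12\int_0^y\partial_sN\,dy'\Bigr).
\]
There is a unique, and smooth, choice of $c(s)$ for which $\oint\partial_y\theta\,dy$ is $0$ when $s<0$ and $2\pi$ when $s>0$. By uniqueness, $\partial_y\theta=\partial_y\arg\psi^0$ for small $s\neq0$, while $\partial_y\theta$ is $0$ for $s\le-\epsilon$ and $1$ for $s\ge\epsilon$. Choose $\theta(s,0)$ smoothly on each half-line, equal to an argument of $\psi^0(s,0)$ for small $s$ and to $0$ for $|s|\ge\epsilon$. Then $\psi=\psi^0$ near $s=0$, so $\psi$ and $w$ extend smoothly across $s=0$.\bull

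We now repeat this pulse periodically in an accelerated frame. Call $F(t,y)$ {\em twisted} if $F(t+1,y)=e^{iy}F(t,y)$. The operators $D_t$ and $\Pi=D_y-t$ preserve smooth twisted functions, and they are symmetric on them with respect to integration over a period cell. For $\beta$ in a fixed compact subinterval of $(0,\infty)$ put
\[
L=\beta D_t+\Pi^2,\qquad M=\Pi D_t+D_t\Pi .
\]

\head{Lemma 4.2.}{\em There are twisted functions $\Psi,\Psi_1$ and real functions $Q,Q_1$ of period $1$ in $t$, all smooth in $(t,y,\beta)$, such that
\[
(L+Q)\Psi=0,\qquad(L+Q)\Psi_1+Q_1\Psi+M\Psi=0.\tag{4.2}
\]
For $t$ within $\frac14$ of an integer $k$, we have $\Psi=e^{iky}$ and $Q=-(t-k)^2$.}

\pf Apply Lemma 4.1 with $\epsilon<1/(4\max\beta)$. Let $\chi$ be smooth and real, with $\chi=0$ for $t\le\frac14$ and $\chi=1$ for $t\ge\frac34$. For $0\le t\le1$ put
\[
\Psi=e^{-i\chi(t)t^2/\beta}\,\psi\Bigl(\frac{t-1/2}\beta,\,y+\frac{t^2}\beta\Bigr),\qquad Q=w-t^2+(\chi t^2)',
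\]
where $w$ has the same arguments as $\psi$. Differentiation gives $(L+Q)\Psi=0$. The stated formulas hold near $t=0$ and $t=1$, so both functions extend smoothly to all $t$. The function $N=|\Psi|^2$ is positive for $t\notin\frac12+\mathbb Z$, and $\oint N\,dy=2\pi$.

Near $t=\frac12$, the function $Q$ is independent of $y$ and $M\Psi$ is a trigonometric polynomial. There we solve $(L+Q)F=-M\Psi$ as an ordinary differential equation for each Fourier coefficient, with $F=0$ at $t=\frac12$. Cut $F$ off in $t$ and extend it as a twisted function. Then
\[
q=\im\bigl(\bar\Psi\,[M\Psi+(L+Q)F]\bigr)
\]
is periodic, and the expression in brackets vanishes near $t=\frac12$. The integral of $q$ over a cell is zero, because $M$ and $L+Q$ are symmetric and $(L+Q)\Psi=0$.

For $h=h_1(t)+ih_2(t,y)$ with $h_1,h_2$ real, we compute
\[
\im\bigl(\bar\Psi(L+Q)(h\Psi)\bigr)=-\beta h_1'N-\partial_y(N\partial_yh_2).
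\]
Define $h_1$ by $2\pi\beta h_1'=\oint q\,dy$ and $h_1(\frac12)=0$. It is periodic and vanishes near $\frac12$. The function $q-\beta h_1'N$ has mean zero in $y$. Hence, where $N>0$, there is a unique periodic solution of
\[
\partial_y(N\partial_yh_2)=q-\beta h_1'N,\qquad h_2(t,0)=0,
\]
and it vanishes near $t=\frac12$. Put $\Psi_1=F+h\Psi$. Then $(L+Q)\Psi_1+M\Psi$ vanishes near the zeros of $\Psi$, and its product with $\bar\Psi$ is real. It therefore equals $-Q_1\Psi$ with $Q_1$ smooth, real and periodic.\bull

\section{Closed beams}

Fix $0\le b_0\in C_c^\infty(\frac13,\frac23)$, normalized so that $b(\omega)=b_0(-\omega_d)$ has integral $1$ over the unit sphere. The wave
\[
u^0(x)=\int_{|\omega|=1}b(\omega)e^{inx\cdot\omega}\,d\omega
\]
solves $(-\Delta-n^2)u^0=0$. It arrives at the origin through a conical region in $x_d>0$ and leaves through the mirror image of that region. We shall lead the outgoing part back into the incoming part.

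\head{Proposition 5.1.}{\em For all large integers $n$ there are $W_n,u_n\in C_c^\infty(\R^d)$, with $W_n$ real, having the following properties.}

(a) {\em $W_n$ is supported in $n^2/5\le|x|\le2n^2$, and it and each of its derivatives are bounded independently of $n$.}

(b) {\em $u_n$ is supported in $|x|\le2n^2$ and equals $u^0$ for $|x|\le n^2/20$.}

(c) $\|u_n\|^2\le Cn^{3-d}$ {\em and} $\|(-\Delta+W_n-n^2)u_n\|^2\le Cn^{-d}$.

\pf {\em Reduction to a half-plane.} Put $\gamma=(d-1)\pi/4$. Stationary phase gives, for $\pm x_d\ge0$,
\[
u^0=\Bigl(\frac{2\pi}{n|x|}\Bigr)^{(d-1)/2}b_0\Bigl(\frac{|x_d|}{|x|}\Bigr)e^{\mp i(n|x|-\gamma)}+O\bigl((n|x|)^{-(d+1)/2}\bigr).\tag{5.1}
\]
The gradient of the remainder obeys the same bound multiplied by $n$.

Write $x=(x',x_d)$, $r=|x'|$ and $X=(r,x_d)/n^2$. For $|X|\ge\frac1{20}$ we seek a potential $W(r,x_d)$ and a wave
\[
u=(2\pi/n^3)^{(d-1)/2}X_1^{-(d-2)/2}\,v(r,x_d).\tag{5.2}
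\]
Under this substitution $-\Delta$ becomes $-\Delta_2+(d-2)(d-4)/(4r^2)$, where $\Delta_2$ is the Laplacian in $(r,x_d)$. Also $\|u\|^2$ is a constant times $n^{-d-1}\int|v|^2\,dr\,dx_d$. The main term of (5.1) corresponds to
\[
v^0=A_0(X)e^{\mp i(n^3|X|-\gamma)},\qquad A_0=X_1^{(d-2)/2}|X|^{-(d-1)/2}b_0(|X_2|/|X|).
\]
Since $A_0$ is homogeneous of degree $-\frac12$, we have $(\Delta_2+n^2)v^0=O(n^{-4})$.

We shall construct a bounded $v$, supported in $\{|X|\le2\}$ and away from the axis $X_1=0$, with $v=v^0$ and $W=0$ for $|X|\le\frac15$. It will satisfy
\[
(-\Delta_2+W-n^2)v=\begin{cases}O(n^{-1})&\hbox{on a set of area }O(n^3),\\O(n^{-2})&\hbox{elsewhere,}\end{cases}\tag{5.3}
\]
where area is measured in $(r,x_d)$.

\smallskip
{\em The geometry.} Introduce polar coordinates $X=(1+s\cos\phi,\,s\sin\phi)$ on the annulus $\frac14<s<\frac34$, with $|\phi|\le\pi$. Put
\[
\phi_0=\arccos(-s),\qquad\tau=\phi/\phi_0,\qquad S=s\phi,\qquad\Xi=-s\phi_0-\sqrt{1-s^2}.
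\]
Let $\mathbf e=(-\sin\phi,\cos\phi)$, and let $\nabla$ denote the gradient in $X$. Since $\Xi'(s)=-\phi_0$,
\[
\mathbf e=\nabla S+\tau\nabla\Xi,\quad\mathbf e\cdot\nabla\Xi=0,\quad\operatorname{div}\mathbf e=0,\quad|\nabla\Xi|=\phi_0,\quad\mathbf e\cdot\nabla\tau=\frac1{s\phi_0}.\tag{5.4}
\]
On the curves $\Gamma_\pm=\{\tau=\pm1\}$ we have $X=\sqrt{1-s^2}\,(\sqrt{1-s^2},\pm s)$, and hence
\[
X_2/|X|=\pm s,\qquad\mathbf e=\mp X/|X|,\qquad S\pm\Xi=\mp|X|.\tag{5.5}
\]
The curves $\Gamma_\pm$ lie on the boundary of the disc $\mathcal D=\{|X|^2<X_1\}$. Because $|X|^2-X_1=s(s+\cos\phi)$, the arcs $|\tau|\le1$ form exactly the part of the annulus outside $\mathcal D$. So each ray of the beam runs inside $\mathcal D$ from the origin to $\Gamma_-$, follows a circular arc outside $\mathcal D$, and returns along a straight line from $\Gamma_+$.

By (5.5), $A_0$ restricts on $\Gamma_+$ and on $\Gamma_-$ to one and the same function $a(s)\in C_c^\infty(\frac13,\frac23)$. Apart from the origin, its support meets $\partial\mathcal D$ nowhere else. Choose a real $\zeta\in C_c^\infty(\frac14,\frac34)$ equal to $1$ near $[\frac13,\frac23]$. Choose also a smooth real $\chi_0$ equal to $0$ near $(-\infty,0]$ and to $1$ near $[1,\infty)$.

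\smallskip
{\em The arcs.} For $|\tau|\le1$ we use the fast variables $t=n\tau$ and $y=n^2\Xi$. Consider functions $e^{in^3S}F(X,t,y)$ with these values substituted. By the first identity in (5.4), the operator $(D_r,D_{x_d})$ acts on $F$ as
\[
\mathcal P=n\mathbf e+\nabla\Xi\,\Pi+n^{-1}\nabla\tau\,D_t+n^{-2}D_X .
\]
Put $\beta=2/(s\phi_0^3)$ and $m=\nabla\Xi\cdot\nabla\tau/\phi_0^2$. The other identities in (5.4) give
\[
\mathcal P\cdot\mathcal P-n^2=\phi_0^2L+n^{-1}\bigl(\phi_0^2mM+2\mathbf e\cdot D_X\bigr)+n^{-2}\mathcal R.\tag{5.6}
\]
Here $\mathcal R$ is a polynomial in $\Pi$, $D_t$, $D_X$ and $n^{-1}$, with smooth coefficients depending only on $X$. With the functions of Lemma 4.2, taken at $\beta=\beta(s)$, define
\[
\begin{aligned}
v&=e^{in^3S}a(s)\bigl[\Psi+n^{-1}\chi_0(n-|t|)\,m\Psi_1\bigr],\\
W&=\zeta(s)\phi_0^2\bigl[Q+n^{-1}\chi_0(n-|t|)\,mQ_1\bigr].
\end{aligned}
\]
Smooth twisted functions are bounded, and they remain twisted under $\Pi$, $D_t$ and $D_X$. So $\mathcal R$ contributes $O(n^{-2})$ to (5.3). The terms of order $1$ cancel by the first equation in (4.2).

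Where $|t|\le n-1$, the terms of order $n^{-1}$ cancel by the second equation in (4.2). Here we use $\mathbf e\cdot D_X(a\Psi)=0$, which holds because $a$ and $\beta$ depend only on $s$. The remaining layers $n-1\le|t|\le n$ have area $O(n^3)$, and the error there is $O(n^{-1})$.

The derivatives of $X,t,y$ of positive order with respect to $(r,x_d)$ are bounded. Hence so are all derivatives of $W$. Since $n$ is an integer, the last statement of Lemma 4.2 shows that near $\Gamma_\pm$
\[
v=a(s)e^{in^3(S\pm\Xi)},\qquad W=-\zeta\phi_0^2(t\mp n)^2=\zeta n^2\bigl(1-|\nabla(S\pm\Xi)|^2\bigr).\tag{5.7}
\]

\smallskip
{\em The junctions.} The function $Z_\pm=S\pm\Xi\pm|X|$ vanishes on $\Gamma_\pm$ by (5.5). By (5.4),
\[
\nabla Z_\pm\cdot\nabla(S\pm\Xi\mp|X|)=|\nabla(S\pm\Xi)|^2-1=(\tau\mp1)^2\phi_0^2 .
\]
On $\Gamma_\pm$ the second gradient on the left equals $2\mathbf e$, which is transverse to $\Gamma_\pm$. So $Z_\pm$ vanishes there to third order. Put $t'=|t|-n$. It follows that $n^3Z_\pm$ is $t'^3$ times a smooth function of $X$. Similarly, $a(s)-A_0(X)$ is $n^{-1}t'$ times a smooth function of $X$.

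In the layers $0\le t'\le1$, which lie in $\overline{\mathcal D}$, put $v=Ae^{i\Phi}$, where
\[
\begin{gathered}
A=(1-\chi_0(t'))a+\chi_0(t')A_0,\qquad\Phi=\mp n^3|X|+\Theta,\\
\Theta=(1-\chi_0(t'))n^3Z_\pm\pm\chi_0(t')\gamma,\qquad W=\zeta(s)\bigl(n^2-|\nabla_x\Phi|^2\bigr).
\end{gathered}
\]
Here $\nabla_x$ is the gradient in $(r,x_d)$. These formulas agree with (5.7) near $t'=0$, and they give $v=v^0$, $W=0$ near $t'=1$.

The function $\Theta$ is a fixed smooth function of $(X,t')$, and each $x$-derivative of such a function gains a factor $n^{-1}$. Therefore $W$ and all its derivatives are bounded, and
\[
\nabla_xA=O(n^{-2}),\qquad\Delta_2A=O(n^{-3}),\qquad\Delta_2\Phi=O(n^{-1}).
\]
For large $n$ we have $\zeta=1$ on the support of $A$, so
\[
(-\Delta_2+W-n^2)v=-e^{i\Phi}\bigl(2i\nabla_x\Phi\cdot\nabla_xA+iA\Delta_2\Phi+\Delta_2A\bigr)=O(n^{-1}).
\]
These layers too have area $O(n^3)$. In the rest of $\mathcal D$ put $v=v^0$ and $W=0$. At all remaining points put $v=W=0$. The resulting functions are smooth and satisfy (5.3).

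\smallskip
{\em Conclusion.} Let $W_n=W$. Obtain $u_n$ by joining $u^0$ to the function (5.2) with a cutoff in $\frac1{20}\le|X|\le\frac1{10}$. By (5.1), the cutoff produces an error $O(n^{-4})$ in the normalization of $v$. The term $r^{-2}v$ has the same size. Both contribute $O(n^{-d-5})$ to the squared norm of the error. By (5.3), that squared norm is therefore at most
\[
Cn^{-d-1}\bigl(n^3n^{-2}+n^4n^{-4}\bigr)\le Cn^{-d}.
\]
Finally, (5.1) and (5.2) give $|u_n|\le C(n|x|)^{-(d-1)/2}$ on $|x|\le2n^2$, so $\|u_n\|^2\le Cn^{3-d}$.\bull

\section{Failure of the pointwise expansion}

Each closed beam produces something close to a jump of the spectral function. Beams of rapidly increasing frequency can be placed in a single potential.

\head{Theorem 6.1.}{\em Let $d\ge2$ and $0\le\sigma<1$. Let $V_0\in C_c^\infty(\R^d)$ be real, and let $U$ be a ball centered at the origin. There are a potential $V\in\V_\sigma$ equal to $V_0$ on $U$, a constant $c_1>0$, and a sequence $\lambda_k=\rho_k^2\to\infty$ such that
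\[
\mu_0\bigl([\lambda_k-\eta_k,\lambda_k+\eta_k]\bigr)\ge c_1\rho_k^{\,d-2-p},\qquad\eta_k=\rho_k^{-p-1/4},\tag{6.1}
\]
where $\mu_0=dE_V(0,0;\cdot)$. Moreover, for every $\alpha\ge0$,
\[
\limsup_{\lambda\to\infty}\ \lambda^{-(d-2-p(1+\alpha))/2}\,\bigl|I_V^\alpha(0,0;\lambda)-I_{V_0}^\alpha(0,0;\lambda)\bigr|>0.\tag{6.2}
\]}

\pf We first rescale Proposition 5.1. Put
\[
K=n^{-2\sigma/(3-\sigma)},\qquad\rho=Kn,\qquad R=n^2/K .
\]
Then $K\le1$, $\rho\to\infty$, $T=\rho^p=n/K^2$ and $K^3=R^{-\sigma}$. The potentials $W^{(n)}(x)=K^2W_n(Kx)$ are supported in $R/5\le|x|\le2R$, and they form a bounded subset of $\V_\sigma$. The functions $u(x)=u_n(Kx)$ and $f=(-\Delta+W^{(n)}-\rho^2)u$ satisfy
\[
\|u\|^2\le C\rho^{2-d}T,\qquad\|f\|^2\le C\rho^{2-d}/(nT)\le C\rho^{1-d}/T.\tag{6.3}
\]
For $|x|\le R/20$ we have $u=\int b(\omega)e^{i\rho x\cdot\omega}d\omega$.

We take $V=V_0+\sum_kW^{(n_k)}$, where the $n_k$ increase so quickly that the annuli are disjoint from one another and from $U\cup\supp V_0$. All such $V$ lie in one bounded subset of $\V_\sigma$. Hence the constants in (A) and Lemma 3.2 do not depend on the choice of the $n_k$.

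Suppose $n_1,\dots,n_{k-1}$ have been chosen. Let $V'$ be the sum of $V_0$ and the first $k-1$ blocks, and let $B$ be a ball about the origin containing its support. We show that (6.1) holds whenever $n=n_k$ is large enough, whatever the later blocks are. Write $\lambda=\rho^2$, $\eta=\rho^{-1/4}/T$ and $J_*=[\lambda-\eta,\lambda+\eta]$. The later blocks vanish on $\supp u$, so
\[
(H-\lambda)u=f+V'u,\qquad\|V'u\|^2\le C_B\rho^{1-d},
\]
where the bound comes from $|u|\le C(\rho|x|)^{-(d-1)/2}$.

Take a real $\chi\in C_c^\infty(\frac12,2)$ equal to $1$ near $1$. By (2.1) and the form of $u$ near the origin,
\[
\langle u,\chi(H/\lambda)\delta_0\rangle=\int b(\omega)\overline{a(\omega)}\,d\omega+o(1)=1+o(1).
\]
Define $G(\lambda')=\chi(\lambda'/\lambda)/(\lambda'-\lambda)$ outside $J_*$, and $G=0$ on $J_*$. Then
\[
1+o(1)=\langle u,1_{J_*}(H)\delta_0\rangle+\langle f,G(H)\delta_0\rangle+\langle V'u,G(H)\delta_0\rangle.\tag{6.4}
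\]
Divide $[\lambda/2,2\lambda]$ into consecutive intervals $J$ of length $1/T$ (the last may be shorter). We have
\[
\sum_J\sup_J|G|^2\le CT^2\rho^{1/2},\qquad\sum_J\sup_J|G|\le CT\rho^{1/4}.
\]
Lemma 3.2 gives $\|G(H)\delta_0\|^2\le C\rho^{d-3/2}T$. By (6.3), the second term on the right of (6.4) is then $O(\rho^{-1/4})$. By both parts of Lemma 3.2, the third term is bounded by
\[
\sum_J\|V'u\|\,\|1_B1_J(H)\|\,\mu_0(J)^{1/2}\sup_J|G|\le\frac{C_B}{\rho T}\sum_J\sup_J|G|\le C_B\rho^{-3/4}.
\]
Since $B$ is already fixed, we can choose $n_k$ so large that $\|u\|\,\mu_0(J_*)^{1/2}\ge\frac12$. With (6.3) this proves (6.1), with $c_1$ independent of $k$.

We turn to (6.2). Put $\nu=dE_V(0,0;\cdot)-dE_{V_0}(0,0;\cdot)$ and $T_k=\rho_k^p$. Fix $\varphi\in C_c^\infty(-1,1)$ with $0\le\varphi\le1$ and $\varphi=1$ near $0$, and let
\[
\varphi_k(\lambda)=\varphi\bigl(T_k(\lambda-\lambda_k)/\delta\bigr).
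\]
Lemma 3.2 applies to $V_0$ with any larger value of $\sigma$. It follows that $\int\varphi_k\,dE_{V_0}(0,0;\cdot)\le C\delta\rho_k^{d-2}/T_k$ for large $k$, with $C$ independent of $\delta$. By (6.1) we can fix $\delta\in(0,1)$ so that, for large $k$,
\[
\int\varphi_k\,d\nu\ge\tfrac12c_1\rho_k^{d-2}/T_k.\tag{6.5}
\]

Take an integer $j>\alpha+1$ and form the fractional derivative
\[
\psi(\lambda)=\frac{(-1)^j}{\Gamma(\alpha+1)\Gamma(j-\alpha-1)}\int_\lambda^\infty(\lambda'-\lambda)^{j-\alpha-2}\varphi^{(j)}(\lambda')\,d\lambda'.
\]
It vanishes for $\lambda\ge1$, and integration by parts shows that it is $O(\langle\lambda\rangle^{-\alpha-2})$. The beta integral gives $\varphi(\lambda')=\int(\lambda-\lambda')_+^\alpha\psi(\lambda)\,d\lambda$. Thus, if $\mathcal I(\lambda)$ denotes the difference of Riesz integrals in (6.2),
\[
\int\varphi_k\,d\nu=(T_k/\delta)^{\alpha+1}\int\psi\bigl(T_k(\lambda-\lambda_k)/\delta\bigr)\,\mathcal I(\lambda)\,d\lambda .
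\]
Suppose (6.2) is false. Then the range $\lambda\ge\lambda_k/2$ contributes $o(\rho_k^{d-2}/T_k)$. The function $\mathcal I$ is $O(\langle\lambda\rangle^{(d-2)/2})$ and vanishes below the spectra. Hence the range $\lambda<\lambda_k/2$ contributes at most
\[
CT_k^{\alpha+1}(T_k\rho_k^2)^{-\alpha-2}\rho_k^d\le C\rho_k^{d-4}/T_k .
\]
This contradicts (6.5).\bull

\head{Corollary 6.1.}{\em Let $d\ge2$. Every $V\in\V_\sigma$ satisfies, at each point $x$,
\[
E(x,x;\lambda)=\sum_{0\le j<1+p/2}a_j(x)\lambda^{d/2-j}+O\bigl(\lambda^{(d-2-p)/2}\bigr).
\]
For some $V\in\V_\sigma$, no finite sum $\sum_{j\ge0}c_j\lambda^{d/2-j}$ approximates $E(0,0;\lambda)$ with error $o(\lambda^{(d-2-p)/2})$. In particular, the expansion {\rm(1.4)} holds throughout $\V_1$, and for each $\sigma<1$ it fails for some potential in $\V_\sigma$.}

\pf For the first statement, apply Theorem 3.1 to $V$ and a compactly supported potential equal to $V$ near $x$, and use (C). The second follows from (6.1), because such a sum changes by only $O(\rho_k^{d-2}\eta_k)=o(\rho_k^{d-2-p})$ across the interval there. Finally, $\V_1\subset\V_\sigma$ for every $\sigma<1$, and $p\to\infty$ as $\sigma\to1$.\bull

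\head{Example.}In the plane, every potential that is bounded with all its derivatives satisfies
\[
E(x,x;\lambda)=\frac{\lambda-V(x)}{4\pi}+O(\lambda^{-1/2}).
\]
There is such a potential, vanishing on the unit disc, for which $E(0,0;\lambda)-\lambda/4\pi$ is not $o(\lambda^{-1/2})$. The conjecture (1.4) would make this difference $O(\lambda^{-\infty})$.\bull

\section{Expansion of Green kernels}

Let $V_1,V_2\in\V_\sigma$ agree on a convex open set $U$. For $0<t\le1$ let $\mathcal G(t,x,y)$ be the distribution kernel of $g(tH_1)-g(tH_2)$.

\head{Theorem 7.1.}{\em If $g\in\K^\kappa$ with $\kappa<p/2$, then $\mathcal G(t,\cdot,\cdot)$ is continuous on $U\times U$, and
\[
\mathcal G(t,x,y)=O(t^\infty)\quad\hbox{as }t\downarrow0,\tag{7.1}
\]
pointwise in $t$ and uniformly on compact subsets of $U\times U$. For the pair of potentials in Theorem {\rm6.1} there is $g\in\K^{p/2}$ for which $\mathcal G(t,\cdot,\cdot)$ is continuous but {\rm(7.1)} fails at $x=y=0$.}

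\pf We may assume $\kappa,\gamma\ge0$. Since the spectra are bounded below, we may also assume that $g$ vanishes far to the left. Use a dyadic partition of unity to write $g=\sum_{j\ge0}g_j$, with $g_0\in C_c^\infty$ and $\supp g_j\subset[2^{j-1},2^{j+1}]$ for $j\ge1$. Lemma 3.3(a), with $\rho^2=1/t$, shows that $g_0$ contributes $O(t^\infty)$.

For $j\ge1$ put $\rho^2=2^j/t$ and $F(\lambda)=g_j(t\lambda)$. Then $|F^{(n)}|\le C_n\rho^{2\gamma+2\kappa n}$. Because $2\kappa<p$, the integral of $|\hat F|$ outside $[-cT,cT]$ is negligible. Its integral over $[-cT,cT]$ is bounded by a power of $\rho$. Write $F=\chi(\cdot/\rho^2)F$, with $\chi\in C_c^\infty(\frac14,4)$ equal to $1$ on $[\frac12,2]$. Fourier inversion and Lemma 3.3(b) give $\int F\,d\nu=O((2^j/t)^{-N})$ for every $N$. The sum over $j$ converges locally uniformly on $U\times U$, which proves continuity and (7.1).

For the second statement we choose numbers $t_k\in(0,\frac12)$ and a subsequence of the $\lambda_k$, and put
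\[
g=\sum_kg_k,\qquad g_k(s)=t_k^{\,p}\,T_k\rho_k^{2-d}\,\varphi_k(s/t_k),
\]
with $\varphi_k$ as in (6.5). The choices are made inductively. First take $t_k\le t_{k-1}^4$ so small that $g_1+\dots+g_{k-1}$ contributes at most $t_k^{2p}$ to $|\mathcal G(t_k,0,0)|$. This is possible by the first part. Then take $\rho_k\ge e^{1/t_k}$ so large that $\supp g_k$ lies to the right of the earlier supports.

On $\supp g_k$ the variable $s$ is comparable to $t_k\rho_k^2$, and
\[
|g_k^{(n)}(s)|\le C_nT_k^{n+1}t_k^{-n}\le C_n's^{p+pn/2}.
\]
So $g\in\K^{p/2}$. For $t_j\le t\le1$, the function $g_j(t\,\cdot)$ is supported in an interval of length at most $2/T_j$ about $\lambda_jt_j/t$. By Lemma 3.2 it contributes $O(t_j^{p/2})$ to $\mathcal G(t,x,y)$, locally uniformly in $(x,y)$. This gives continuity. It also shows that the terms $j>k$ contribute $O(t_k^{2p})$ to $\mathcal G(t_k,0,0)$. By (6.5) we conclude that
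\[
\mathcal G(t_k,0,0)\ge\tfrac12c_1t_k^{\,p}-O(t_k^{2p}),
\]
so (7.1) fails.\bull

\head{Example.}The function $g(s)=\exp\bigl(-i(1+s^2)^{\theta/2}\bigr)$, with $\theta>0$, belongs to $\K^{\theta-1}$ but not to $\K^{-1}$. The results of \cite{EF} therefore give its locality only after averaging in $t$. Theorem 7.1 gives pointwise locality for all potentials in $\V_0$ whenever $\theta<3/2$. It applies also to $g(s)=e^{-is}$, a case in which the conclusion is familiar from Fujiwara's construction of the Schr\"odinger propagator \cite{Fu}.\bull

\end{document}
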